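# Harmonic Sums in Twist-Two Anomalous Dimensions to All Loop Orders

Claude

*Autonomous unpublished manuscript*

## Abstract

The anomalous dimension of the twist-two operator of even spin $N$ in planar $\mathcal N=4$ super Yang–Mills theory is described by the quantum spectral curve. We prove that the perturbative twist-two solutions of these equations satisfy the principle of maximal transcendentality at every loop order, with all wrapping corrections included. That is, the $\ell$-loop coefficient is a fixed rational linear combination of products of multiple zeta values and harmonic sums at $N$, of total weight $2\ell-1$. We also prove the reciprocity property of the large-spin expansion to all orders. Both results come from a recurrence in the spin which, in a suitable basis, is homogeneous with respect to the weight.

## Notations

| Symbol | Meaning |
|---|---|
| $S_{m_1,\dots,m_r}(n)$ | harmonic sum; see Definition 2.1 |
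| $\mathcal Z_n$, $\mathcal H_n$ | constants and sequences of weight $n$; see Definition 2.1 |
| $h,\ v,\ x,\ w$ | $h^2=-g^2$, $\ w=x+1/x$, $\ v=hw$ |
| $\tilde f$, $\bar f$ | $f(1/x)$, $f(-x)$; in particular $\bar v=-v$ |
| $[x^n]f$ | the coefficient of $x^n$ in $f$, and likewise for $v$ and $w$ |
| $f\equiv f'$ | congruence modulo $h^2$ in the expansion at fixed $v$ |
| $E_{ab}$ | the $4\times4$ matrix unit |

## 1. Introduction

Harmonic sums [7, 23] describe how the anomalous dimensions of twist-two operators depend on the spin. Ablinger's thesis [1] develops their algebra, their asymptotic expansions, and algorithms which express a given perturbative coefficient in terms of them. Such algorithms treat one order at a time. They do not tell us whether these functions suffice at every order in a four-dimensional gauge theory.

The sharpest expectation concerns planar $\mathcal N=4$ super Yang–Mills theory. There the twist-two anomalous dimension is
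$$\gamma(N)=8S_1(N)\,g^2+\cdots,\qquad g^2=\frac{g_{\rm YM}^2N_c}{16\pi^2}.$$
The principle of maximal transcendentality of Kotikov and Lipatov [14, 15] predicts that the coefficient of $g^{2\ell}$ is a combination of harmonic sums and zeta values of weight $2\ell-1$. A second prediction is reciprocity [4, 9]: as a function of the conformal spin, $\gamma$ has a large-spin expansion in the quadratic Casimir.

These principles underlie the four- and five-loop results [3, 16, 19] and the six- and seven-loop results [21, 20]. They supply an ansatz, whose coefficients are fitted to values at fixed spins. Derivations with symbolic spin exist at fixed low orders for the asymptotic Bethe ansatz [17, 5]. Lee and Onishchenko gave an order-by-order method with symbolic spin for the related ABJM model [18]. At fixed spin, Marboe and Volin solve the quantum spectral curve of Gromov, Kazakov, Leurent and Volin [10, 11] in terms of multiple zeta values [22]. Reciprocity has been derived from crossing symmetry under assumptions on the conformal field theory [2]. We are not aware of an all-order proof of maximal transcendentality for $\gamma(N)$, even for the asymptotic Bethe ansatz.

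The main goal of this paper is to deduce both principles, to all orders, from the full quantum spectral curve (Theorems 3.3 and 3.4). The theorems concern all perturbative solutions in the sense of Definition 3.1, and they show in particular that $\gamma$ is unique. We do not prove that these equations describe the gauge theory, or that a solution exists to all orders. Both are assumed in the weak-coupling computations cited above.

The proof lowers the spin to zero by Schlesinger transformations of a difference system, a tool going back to Birkhoff [6] (see also [8]). At spin zero the system is solved by multiple zeta values, and the gluing conditions of [11, 12] take a very simple form. The main new step is a basis in which each Schlesinger transformation is a power series in the single variable $h/(k+1+\gamma/2)$, where $k$ is the running spin. This plays a role similar to that of Henn's canonical form for Feynman integrals [13].

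Section 2 collects facts on harmonic sums, and Section 3 states the equations and the theorems. In Section 4 we lower the spin, and in Section 5 we derive the relations at spin zero. Section 6 contains the homogeneous recurrence. Maximal transcendentality is proved in Section 7 and reciprocity in Section 8.

## 2. Definition and Structure of Harmonic Sums

**Definition 2.1.** For non-zero integers $m_1,\dots,m_r$ let
$$S_{m_1,\dots,m_r}(n)=\sum_{n\ge i_1\ge\dots\ge i_r\ge1}\ \prod_{\nu=1}^r\frac{\operatorname{sign}(m_\nu)^{i_\nu}}{i_\nu^{|m_\nu|}} .$$
Its weight is $|\mathbf m|=\sum|m_\nu|$. Let $\mathcal Z_n$ be the $\mathbb Q$-span of the multiple zeta values of weight $n$, with $\mathcal Z_0=\mathbb Q$. Let $\mathcal H_n$ be the $\mathbb Q$-span of the sequences $z\,S_{\mathbf m}$ with $z\in\mathcal Z_{n-|\mathbf m|}$, where the empty index gives $S_{\mathbf m}=1$.

The following facts are standard; see [1, Chapter 2].

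**Lemma 2.2.**

1. $\mathcal H_a\mathcal H_b\subseteq\mathcal H_{a+b}$, and a product of harmonic sums is a $\mathbb Q$-linear combination of harmonic sums of the same total weight.
2. For $a\ge1$, the sum $\sum_{k=0}^{n-1}(\pm1)^k(k+1)^{-a}S_{\mathbf m}(k)$ is a $\mathbb Q$-linear combination of harmonic sums at $n$ of weight $a+|\mathbf m|$.
3. For positive indices, $S_{\mathbf m}(n)=\sum_i z_iS_1(n)^i+O(n^{-1}\log^{|\mathbf m|}n)$ with $z_i\in\mathcal Z_{|\mathbf m|-i}$.
4. Along the even integers, and along the odd integers, every harmonic sum has an asymptotic expansion in $\mathbb C[\log n][[1/n]]$.

## 3. Definition and Structure of the $\mathbf P\mu$-System

### 3.1 Perturbative Solutions

The spectral parameter $u$ and the Zhukovsky variable $x$ are related by $u=g(x+1/x)$. We put
$$v=-iu,\qquad h=-ig,\qquad X=hx,\qquad \tilde X=h/x .$$
Then $v=X+\tilde X$ and $h^2=X\tilde X$, and the shift $u\to u+i$ becomes $v\to v+1$. Let
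$$\mathcal O=\mathbb C[[h^2]],\qquad \mathbb K=\mathbb C((h)),\qquad \mathcal D=\mathbb C[[X,\tilde X]][h^{-1}].$$

An element of $\mathcal D$ has two expansions in $h$. At fixed $x$ the coefficients are Laurent polynomials in $x$. At fixed $v$, where $\tilde X=h^2/v+\cdots$, they are Laurent series in $v$. The elements with $\tilde f=f$ form the ring $\mathbb C[[v,h^2]][h^{-1}]$ and have no pole at $v=0$. On $X^{-1}\mathbb C[[X,\tilde X]]$, reduction modulo $h^2$ at fixed $v$ means setting $\tilde X=0$ and $X=v$.

Let $\chi=-E_{14}+E_{23}-E_{32}+E_{41}$. The word *symplectic* refers to this form.

**Definition 3.1.** Let $N\ge2$ be even. A *perturbative twist-two solution* of spin $N$ is a triple $(\gamma,P,\mu)$ with the following properties.

**(P1)** $\gamma\in h^2\mathcal O$, and its coefficient of $h^2$ is non-zero. We put $\delta=\gamma/2$ and $j_k=k+\delta$.

**(P2)** $P$ is a column vector with entries
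$$P_1=x^{-2}f_1,\quad P_2=X^{-1}f_2,\quad P_3=a_3+x^{-2}f_3,\quad P_4=a_4X+X^{-1}f_4 .$$
Here $a_3,a_4\in\mathcal O$ and $f_i\in\mathbb C[[\tilde X^2,h^2]]$, and $f_1,f_2$ are units. Thus $P_i=a_iv^{i-3}+O(v^{i-5})$ for large $v$, where $a_1/h^2$ and $a_2$ are units of $\mathcal O$. The leading coefficients satisfy
$$a_1a_4=-\tfrac16\,\delta(\delta+3)(j_N-1)(j_N+2),\qquad a_2a_3=-\tfrac12(\delta+1)(\delta+2)\,j_N(j_N+1).\tag{3.1}$$

**(P3)** $\mu$ is an antisymmetric $4\times4$ matrix of Laurent series in $h$. Its coefficients are meromorphic in $v$, have poles only at integers, and grow at most polynomially as $|\operatorname{Im}v|\to\infty$ in vertical strips. The expansion of $\mu$ at $v=0$ lies in $\mathcal D$, and there
$$\mu(v+1)=\tilde\mu=\mu+P\tilde P^{\mathsf T}-\tilde PP^{\mathsf T},\qquad \tilde P=\mu\chi P .\tag{3.2}$$

**Remark 3.2.** This is the $\mathbf P\mu$-system [10] for twist two and scaling dimension $N+2+\gamma$, with the weak-coupling ansatz and regularity conditions of [22]. We use the customary gauge in which each $P_i$ has a definite parity.

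**Theorem 3.3 (Maximal Transcendentality).** *There are elements $\Gamma_\ell\in\mathcal H_{2\ell-1}$, for $\ell\ge1$, such that for every even $N\ge2$ and every perturbative twist-two solution of spin $N$,*
$$\gamma=\sum_{\ell\ge1}\Gamma_\ell(N)\,g^{2\ell}.$$

**Theorem 3.4 (Reciprocity).** *Suppose that solutions exist for infinitely many even $N$. Then there is a power series $\mathcal P(y)$ in $g$, with coefficients in $\mathbb C[\log y][[y^{-2}]]$, such that at each order in $g$*
$$\gamma(N)\sim\mathcal P\Big(N+\frac12+\frac{\gamma(N)}2\Big)\qquad(N\to\infty\text{ along these spins}).$$

Until Section 7 we fix one solution. The matrix $U=1+PP^{\mathsf T}\chi$ is symplectic. At fixed $v$, its coefficients are Laurent polynomials in $v$.

**Lemma 3.5.** *We have $\mu(v+1)=U\mu U^{\mathsf T}$. The matrix $\mathfrak m=U\mu$ has no pole at $v=0$, and $\tilde P=\mathfrak m\chi P$.*

*Proof.* By (3.2), $\tilde P^{\mathsf T}=P^{\mathsf T}\chi\mu$. Since $\chi\mu\chi$ is antisymmetric, $\tilde P^{\mathsf T}\chi P=0$. Expanding $U\mu U^{\mathsf T}$ now gives the first identity near $v=0$, and analytic continuation gives it everywhere. Moreover $\mathfrak m=\mu+P\tilde P^{\mathsf T}$. Hence $\mathfrak m\chi P=\tilde P$, and (3.2) shows $\tilde{\mathfrak m}=\mathfrak m$. ∎

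### 3.2 Gauge Transformations

For $\varepsilon=\pm1$ put $\sigma_\varepsilon=\operatorname{diag}(1,-\varepsilon,\varepsilon,-1)$ and
$$J_\varepsilon=\chi\sigma_\varepsilon=E_{14}+E_{41}+\varepsilon(E_{23}+E_{32}).$$
We abbreviate $\sigma=\sigma_+$ and $J=J_+$. Then $\bar P=\sigma P$.

A *gauge of sign $\varepsilon$* is a matrix $M(z)\in{\rm Sp}_4(\mathbb K[z])$ with $M(-z)=\sigma_\varepsilon M(z)\sigma$. We attach to it
$$T=M(v+\tfrac12),\qquad p=TP,\qquad A=M(v+\tfrac12)\,U\,M(v-\tfrac12)^{-1},\qquad F=AJ_\varepsilon .$$
From $M(v-\frac12)=\sigma_\varepsilon\bar T\sigma$ and $UJ=J-P\bar P^{\mathsf T}$ we obtain
$$\bar A=\sigma_\varepsilon A^{-1}\sigma_\varepsilon,\qquad F=T\,UJ\,\bar T^{\mathsf T}=TJ\bar T^{\mathsf T}-p\,\bar p^{\mathsf T}.\tag{3.3}$$

The formulas $p=TP$ and $F=T\,UJ\,\bar T^{\mathsf T}$ make sense for every $T\in{\rm Sp}_4(\mathbb K[v])$. We call the rows $e_1,\dots,e_4$ of such a matrix a *basis* and write $F_{ab}=(e_a,e_b)$. This form is linear over $\mathbb K[v]$ in the first argument, and $(e_b,e_a)=\overline{(e_a,e_b)}$. In particular the diagonal entries of $F$ are even in $v$. Replacing $T$ by $T'T$ replaces $(p,F)$ by $(T'p,\ T'F\bar T'^{\mathsf T})$.

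**Definition 3.6.** A *frame of type $(\varepsilon,j)$* is a gauge of sign $\varepsilon$ such that for large $v$
$$A=1+D/v+O(v^{-2}),\qquad D=\operatorname{diag}(d_1,d_2,d_3,d_4)=\operatorname{diag}(\delta,j,-j,-\delta).$$
We also use the word for its basis.

Put $(c,c')=(4,1)$ if $\varepsilon=1$, and $(c,c')=(1,4)$ if $\varepsilon=-1$. By (3.3), the coefficient of $v^{-2}$ in $\log A$ anticommutes with $\sigma_\varepsilon$. So its $(3,3)$ and $(c',3)$ entries vanish. Every frame therefore satisfies
$$F_{32}=\varepsilon\Big(1-\frac jv+\frac{j^2}{2v^2}\Big)+O(v^{-3}),\qquad F_{c'2}=O(v^{-3}),\qquad F_{c'c}=1+\frac{d_{c'}}v+O(v^{-2}).\tag{3.4}$$
Apart from the entries $F_{14},F_{41},F_{23},F_{32}$, all entries are $O(v^{-2})$.

We use two kinds of symplectic changes of basis:
$$\begin{aligned}B_\varepsilon(t,r)&:\quad e_c\mapsto e_c+te_2,\qquad e_3\mapsto e_3+re_2-\varepsilon te_{c'}\qquad(t\in\mathbb K,\ r\in\mathbb K[v]),\\ \Pi&:\quad(e_2,e_3)\mapsto(e_3,-e_2).\end{aligned}$$
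The remaining vectors are unchanged. For fixed $\varepsilon$ the matrices $B_\varepsilon(t,r)$ compose by adding their parameters. The matrix $\Pi$ turns a frame of type $(\varepsilon,j)$ into one of type $(-\varepsilon,-j)$. Constant diagonal symplectic matrices preserve the type.

## 4. Reducing the Spin

**Lemma 4.1.** *There is a frame $M_N\in{\rm Sp}_4(\mathcal O[z])$ of type $(+,j_N)$ which is lower unipotent and has $\deg(M_N)_{ab}\le a-b$. In particular its vector $p$ satisfies $p_a=O(v^{a-3})$.*

*Proof.* Let $\Lambda=\operatorname{diag}(\frac32,\frac12,-\frac12,-\frac32)$ and $a=(a_1,\dots,a_4)^{\mathsf T}$. Then
$$(v+\tfrac12)^\Lambda\,U\,(v-\tfrac12)^{-\Lambda}=1+H/v+O(v^{-2}),\qquad H=\Lambda+aa^{\mathsf T}\chi\in\mathfrak{sp}_4(\mathcal O).$$
The characteristic polynomial of $H$ is
$$(\nu^2-\tfrac94)(\nu^2-\tfrac14)-3a_1a_4(\nu^2-\tfrac14)+a_2a_3(\nu^2-\tfrac94).$$
By (3.1) its roots are $\pm\nu_1$ and $\pm\nu_2$, with $\nu_1=\frac32+\delta$ and $\nu_2=\frac12+j_N$. They are distinct modulo $h^2$, so $H$ is diagonalizable over $\mathcal O$. Let $y_1,y_2$ be primitive eigenvectors for $\nu_1,\nu_2$. They span an isotropic plane.

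Modulo $h^2$ the first row of $H$ is $(\frac32,0,0,0)$. So the first coordinate of $y_1$ is a unit, and that of $y_2$ vanishes modulo $h^2$. Suppose the second coordinate of $y_2$ vanished as well. Then the second row of $(\nu_2-\Lambda)y_2=a\,(a^{\mathsf T}\chi y_2)$ would give $a^{\mathsf T}\chi y_2\equiv0$, and hence $y_2\equiv0$, a contradiction.

Thus there is a lower unipotent $C\in{\rm Sp}_4(\mathcal O)$ such that $H'=CHC^{-1}$ is upper triangular with diagonal $(\nu_1,\nu_2,-\nu_2,-\nu_1)$. Apply the gauge $z^{-\Lambda}Cz^\Lambda$. By (3.3), the entry $(\log A)_{ab}$ is then a series in $v^{a-b-1},v^{a-b-3},\dots$. The leading coefficients form the upper triangular matrix $H'-\Lambda$, whose diagonal is $(\delta,j_N,-j_N,-\delta)$.

The only terms that still prevent us from having a frame are the second terms of the entries $(3,1)$, $(4,2)$ and $(4,1)$. The first two are linked by the condition $\log A\in\mathfrak{sp}_4$. Apply the gauge $z^{-\Lambda}(1+Z/z^2)z^\Lambda$ with $Z=\alpha(E_{42}-E_{31})+\alpha'E_{41}$. It adds $[Z,H']-2Z$ to the matrix of second coefficients and leaves the leading ones unchanged.

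The resulting linear system for $\alpha,\alpha'$ is triangular. Its diagonal entries are $\nu_1+\nu_2-2=N+2\delta$ and $2\nu_1-2=1+2\delta$, which are units. So the remaining terms can be removed. ∎

**Lemma 4.2.** *Consider a frame of type $(\varepsilon,j)$ with $\beta=[v^{-2}]F_{22}\ne0$ and $j+1\ne d_{c'}$. Put*
$$r_1=\frac{\varepsilon(2j+1)}\beta,\qquad r=r_1\big(v+\tfrac12\big),\qquad t=-\frac{\varepsilon r_1\,[v^{-2}]F_{2c}}{j+1-d_{c'}} .$$
*Then $B_\varepsilon(t,r)$ transforms it into a frame of type $(\varepsilon,-j-1)$.*

*Proof.* The matrix $B_\varepsilon(t,r_1z)$ has the parity required of a gauge. Let $f_a$ be the new basis. By (3.4),
$$(f_3,f_2)=\varepsilon+\frac{r_1\beta-\varepsilon j}{v}+O(v^{-2})=\varepsilon\Big(1+\frac{j+1}v\Big)+O(v^{-2}).$$
The entry $(f_3,f_3)$ is even, and its constant term is $\varepsilon r_1(2j+1)-r_1^2\beta=0$. Next,
$$(f_3,f_c)=F_{3c}+rF_{2c}-\varepsilon tF_{c'c}+t\,(f_3,f_2).\tag{4.1}$$
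Its constant term is zero. Its coefficient of $v^{-1}$ is $r_1[v^{-2}]F_{2c}+\varepsilon t(j+1-d_{c'})=0$. All other entries on or below the diagonal, apart from the conjugates of these, change by $O(v^{-2})$. ∎

**Proposition 4.3.** *There are frames $M_k\in{\rm Sp}_4(\mathcal O[z])$ of type $((-1)^k,j_k)$, for $0\le k\le N$, whose bases satisfy*
$$T_k=B_{(-1)^k}(t_k,r_k)\,\Pi\,T_{k+1},\qquad\deg r_k\le1 .$$
*Let $p^\circ$ and $A^\circ$ belong to the gauge $B_+(-t_0,0)M_0$. Then $A^\circ\equiv1+\beta v^{-2}E_{23}$ with $\beta\ne0$. Moreover $p^\circ_1\equiv0$ and $p_4^\circ\equiv\lambda v$ with $\lambda\ne0$. Modulo $h^2$, the entry $p_2^\circ$ has a simple pole at $v=0$ and $p_3^\circ$ has none.*

*Proof.* For any gauge over $\mathcal O$, the entries of $p$ lie in $X^{-1}\mathbb C[[X,\tilde X]]$. Modulo $h^2$ they therefore have at most simple poles. For a frame, (3.3) shows that modulo $h^2$ the matrix $J_\varepsilon-F$ is the polar part of $p\bar p^{\mathsf T}$ at $v=0$.

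For $M_N$ we can write
$$p_1\equiv0,\qquad p_2\equiv a_2/v,\qquad p_3\equiv b/v+b_0,\qquad p_4\equiv\kappa/v+\kappa_0+\lambda v .$$
The coefficients of $v^{-1}$ in $F_{23}$, $F_{42}$ and $F_{43}$ give in turn $-a_2b_0\equiv N$, then $\kappa_0=0$, then $\kappa=0$. The exact coefficient of $v^{-1}$ in $F_{14}$ gives $\delta=a_1[v]p_4$. So $\lambda\neq0$ by (P1).

Hence $F$ is *split*: modulo $h^2$, its rows and columns $1$ and $4$ agree with those of $J_\varepsilon$.

Consider any split frame over $\mathcal O$. Modulo $h^2$, its middle block has determinant $-1$ and poles of order at most two. By (3.4),
$$F_{22}F_{33}\equiv\Big(1+\frac{j^2}{2v^2}\Big)^2-\frac{j^2}{v^2}-1=\frac{j^4}{4v^4}.\tag{4.2}$$
If $j\not\equiv0$, then $[v^{-2}]F_{22}$ and $[v^{-2}]F_{33}$ are therefore units.

Now apply Lemma 4.2 to $\Pi M_{k+1}$, which has type $((-1)^k,-j_k-1)$. The denominator of $t_k$ is $-(k+2\delta)$ for even $k$ and $-k$ for odd $k$. Its numerator is divisible by $h^2$, because the frame is split. For $k\ge1$ we get $t_k\equiv0$. Then $M_k$ is again split, and $p_1,p_4$ are unchanged modulo $h^2$. For $k=0$ we still get $t_0\in\mathcal O$, by (P1).

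Modulo $h^2$, the gauge $B_+(-t_0,0)M_0$ is a split frame with $j=0$, and $F_{22}\not\equiv0$. Thus (3.4) and (4.2) give $F_{23}\equiv1$ and $F_{33}\equiv0$. The assertions follow. ∎

## 5. Relations at Spin Zero

In this section $A$, $F$ and $p$ belong to $M_0$. Thus $D=\delta\operatorname{diag}(1,1,-1,-1)$ is divisible by $h^2$. Limits are taken order by order in $h$.

**Lemma 5.1.** *The limit*
$$\Phi(v)=\lim_{n\to\infty}A(v+1)^{-1}\cdots A(v+n)^{-1}\,e^{DS_1(n)}\tag{5.1}$$
*exists locally uniformly away from the negative integers. It is symplectic and meromorphic, and $\Phi(v)=A(v)\Phi(v-1)$. As $v\to\infty$ in $\operatorname{Re}v\ge-2$, we have $\Phi(v)=v^D(1+o(1))\,e^{\gamma_ED}$, where $\gamma_E$ is Euler's constant.*

*Proof.* At each order in $h$ there is an exponent $m$ with
$$(v-1)^{-D}A(v)^{-1}v^D=1+O(|v|^{-2}\log^m|v|).$$
So, after finitely many factors, (5.1) telescopes into an absolutely convergent product. This product tends to $1$ as $v\to\infty$ in the half-plane. Finally $(v+n)^{-D}e^{DS_1(n)}\to e^{\gamma_ED}$. ∎

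The Taylor series of $\Phi$ at $v=0$ has entries in $\mathbb C[[v,h^2]]$. We define
$$q=\Phi^{-1}p .$$

**Lemma 5.2 (Gluing).** *There is $\omega\in\mathbb K^*$ such that*
$$q_3(x)=\omega^{-1}q_1(-1/x),\qquad q_4(x)=-\omega^{-1}q_2(-1/x).\tag{5.2}$$

*Proof.* Put $\Phi_-(v)=\sigma\Phi(-v)\sigma$. By (3.3), $\Phi_-(v+1)=A(v)\Phi_-(v)$. Let
$$\mu_0=M_0(v-\tfrac12)\,\mu\,M_0(v-\tfrac12)^{\mathsf T},\qquad\mathfrak m_0=A\mu_0=M_0(v+\tfrac12)\,\mathfrak m\,M_0(v-\tfrac12)^{\mathsf T}.$$
Lemma 3.5 shows that $\mathfrak m_0$ has no pole at $v=0$, and that
$$\mathfrak m_0(v+1)=A(v+1)\,\mathfrak m_0(v)\,A(v)^{\mathsf T},\qquad\tilde p=\mathfrak m_0J\bar p .$$

Hence $L=\Phi^{-1}\mathfrak m_0\,(\Phi_-^{\mathsf T})^{-1}$ is periodic in $v$ and has no pole at $v=0$. Its coefficients are thus entire, periodic and of polynomial growth in a strip. So $L$ is constant. Since $\Phi_-$ is symplectic, the last identity becomes
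$$\tilde q=LJ\bar q .\tag{5.3}$$

It remains to determine $L$. Put $\Omega=\Phi(v-1)^{-1}\Phi_-(v)$. Then
$$\mu_0=\Phi(v-1)\,L\,\Omega^{\mathsf T}\,\Phi(v-1)^{\mathsf T},$$
so $L\Omega^{\mathsf T}$ is antisymmetric. By Lemma 5.1, $\Omega\to e^{\mp i\pi D}$ as $v\to\pm i\infty$. For both signs we therefore have
$$L_{ab}\,e^{\pm i\pi d_b}=-L_{ba}\,e^{\pm i\pi d_a}.$$
As $\delta\ne0$, this forces $L=\omega(E_{12}-E_{21})+\omega'(E_{34}-E_{43})$.

The first two components of (5.3) now read $\tilde q_1=\omega\bar q_3$ and $\tilde q_2=-\omega\bar q_4$. If $\omega$ were zero, then $q_1=q_2=0$, and the other two components would give $q=0$. This is impossible, so (5.2) holds. ∎

From now on all expansions in $h$ are taken at fixed $x$, unless the sign $\equiv$ is used. We write $w=x+1/x=v/h$ and $\Delta=\delta/h$.

**Lemma 5.3.** *After multiplying all frames by one constant diagonal symplectic matrix, we have $\omega=1$, $[x^{-1}]q_2=1$ and*
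$$q=(0,\ 1/x,\ 0,\ x)^{\mathsf T}+O(h).\tag{5.4}$$
*Moreover $\Phi$ contains no negative powers of $h$.*

*Proof.* Let $B=B_+(t_0,0)$. By Proposition 4.3 and (5.1), $B^{-1}\Phi B\equiv1+\varphi(v)E_{23}$ with $\varphi$ holomorphic at $0$. So $q^\circ=B^{-1}q$ satisfies
$$q_1^\circ\equiv0,\qquad q_2^\circ\equiv b/v+O(1),\qquad q_4^\circ\equiv\lambda v,\qquad b\lambda\ne0 .$$
Also $q_1=q_1^\circ$, $\ q_2=q_2^\circ$ and $q_4=q_4^\circ+t_0q_2^\circ$.

All these entries lie in $X^{-1}\mathbb C[[X,\tilde X]]$. If $f$ lies in this module and $f\equiv b_{-1}/v+b_0+b_1v+\cdots$, then at fixed $x$
$$f=\frac{b_{-1}}{hx}+(b_0+*\,x^{-2})+h\,(b_1x+*\,x^{-1}+*\,x^{-3})+O(h^2),$$
where the stars denote complex numbers. Thus $q_1=O(1)$ and $q_2=b/(hx)+O(1)$.

By (5.2), the lowest term in $h$ of $q_4$ is then a multiple of $x$. So the terms of orders $h^{-1}$ and $h^0$ in $q_4$ vanish. The first of these facts gives $t_0\equiv0$. The term of order $h$ contains $\lambda x\ne0$. Consequently $\omega$ has valuation $-2$ in $h$.

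Now multiply the frames by
$$W=\operatorname{diag}(\kappa_1,\kappa_2,\kappa_2^{-1},\kappa_1^{-1}),\qquad\kappa_2=\frac1{[x^{-1}]q_2},\qquad\kappa_1=\frac1{\omega\kappa_2}.$$
Both $\kappa_i$ have valuation $1$. The vector $q$ becomes $Wq$, and $\omega$ becomes $\kappa_1\kappa_2\omega=1$. Now (5.4) follows from (5.2).

Finally $\Phi$ becomes $W\Phi W^{-1}$. Only the lower left $2\times2$ block is multiplied by factors of negative valuation, namely $-2$. This block was divisible by $h^2$, because $t_0\equiv0$. ∎

We keep this normalization. For $f=\sum f_nx^n$ put $[f]_-=\sum_{n>0}(f_{-n}-f_n)x^{-n}$. This is the projection onto negative powers of $x$ along the polynomials in $w$. Then (3.3) gives
$$p=\Phi q,\qquad F=J-[\,p\,\bar p^{\mathsf T}]_-,\qquad\Delta=[w^{-1}]F_{14}.\tag{5.5}$$
In particular $F$ is a power series in $1/w$ whose coefficients lie in $\mathbb C[[h]]$. We refer to them as *the coefficients of $F$*.

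**Lemma 5.4.** *We have $\Phi=1+\sum_{n\ge1}h^n\phi_n(F)$. The entries of $\phi_n$ are universal polynomials in $w$ and finitely many coefficients of $F$, with coefficients in $\mathcal Z_n$.*

*Proof.* The shift $v\to v+i$ by a positive integer $i$ replaces $1/w$ by $\sum_{m\ge0}(-w)^m(h/i)^{m+1}$. Hence
$$A(v+i)^{-1}=1+\sum_{m\ge1}(h/i)^m\alpha_m ,$$
where the $\alpha_m$ are polynomials over $\mathbb Q$ in $w$ and the coefficients of $F$. Also $D=h\Delta\operatorname{diag}(1,1,-1,-1)$.

Treat the coefficients of $F$ as constants, and expand the finite product (5.1). The coefficient of $h^n$ is a combination of harmonic sums of weight $n$ with positive indices. By Lemma 2.2(3) it is a polynomial in $S_1$ plus a term tending to zero. Since the limit exists, it equals the constant term of this polynomial. ∎

It follows that $p=q+O(h)$, and therefore
$$F=J+(E_{22}-E_{44})\,x^{-2}+O(h).\tag{5.6}$$

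## 6. Finding a Recurrence in the Spin

Let $\mathcal G_\varepsilon$ be the group generated by the matrices $B_\varepsilon(t,r)$ with $\deg r\le2$ and the matrices $\operatorname{diag}(1,\kappa,\kappa^{-1},1)$ with $\kappa\in\mathbb K^*$. The *orbit* of a frame of sign $\varepsilon$ is the $\mathcal G_\varepsilon$-orbit of its basis. By Proposition 4.3, the frames $M_k$ and $\Pi M_{k+1}$ have the same orbit.

Every basis in an orbit satisfies $F_{c'2}=O(w^{-3})$, $F_{22}=O(w^{-2})$, $F_{c2}=O(w^{-2})$ and $F_{32}=O(1)$.

**Definition 6.1.** A basis in an orbit is *reduced* if
$$F_{22}=w^{-2}+O(w^{-4}),\qquad F_{12},\ F_{32},\ F_{42}=O(w^{-3}).$$

**Lemma 6.2.** *Consider a basis in an orbit such that $\beta=[w^{-2}]F_{22}$ is a non-zero square. Then the orbit contains a reduced basis, which is unique up to the sign of $(e_2,e_3)$. It is obtained by applying*
$$R(F)=\operatorname{diag}(1,\beta^{-1/2},\beta^{1/2},1)\;B_\varepsilon(t,r),$$
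*where $t=-\beta^{-1}[w^{-2}]F_{c2}$, and $-r$ is the polynomial part of $F_{32}/F_{22}$.*

*Proof.* Under $B_\varepsilon(t,r)$ the entry $F_{c2}$ becomes $F_{c2}+tF_{22}$. The entry $F_{32}$ becomes $F_{32}+rF_{22}+O(w^{-3})$. The entries $F_{22}$ and $F_{c'2}$ do not change. ∎

When $\beta=1+O(h)$, we always take $\beta^{1/2}=1+O(h)$. The next proposition is the key step.

**Proposition 6.3.** *There are series*
$$Y^\varepsilon(F,s)=1+\sum_{n\ge1}s^n\,\tau^\varepsilon_n(F),$$
*where the entries of $\tau_n^\varepsilon$ are universal polynomials over $\mathbb Q$ in $w$ and finitely many coefficients of $F$, with the following property.*

*Let $f$ be a frame of type $(\varepsilon,-j)$ with $s=h/j\in h\,\mathbb C[[h]]$. Let $e$ be a reduced basis in its orbit whose matrix $F$ has coefficients in $\mathbb C[[h]]$. Then $Y^\varepsilon(F,s)\,e$ is a reduced basis in the orbit of $\Pi f$.*

*Proof.* After rescaling $f$ by a diagonal element of $\mathcal G_\varepsilon$, we have $f=B_\varepsilon(t,r)e$. Write $F_{22}=w^{-2}+\varphi w^{-4}+\cdots$. On the one hand $(f_3,f_2)=rF_{22}+O(w^{-3})$. On the other hand (3.4) gives
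$$(f_3,f_2)=\varepsilon\Big(1+\frac1{sw}+\frac1{2s^2w^2}\Big)+O(w^{-3}).$$
Comparing the two expressions, we get
$$r=\varepsilon\Big(w^2-\varphi+\frac ws+\frac1{2s^2}\Big).$$
The coefficient of $w^{-1}$ in (4.1) must vanish. Since $F_{2c}=O(w^{-3})$, this gives
$$t=-\varepsilon s\;\frac{[w^{-1}]\big(F_{3c}+\varepsilon w^2F_{2c}\big)}{1-s\,[w^{-1}]F_{c'c}} .$$
So $t$ is a power series in $s$ without constant term.

Put $\hat e=e_3+\varepsilon(w^2-\varphi)e_2-\varepsilon te_{c'}$, and define
$$\begin{aligned}e_2'&=2\varepsilon s^2f_3&&=(1+2sw)\,e_2+2\varepsilon s^2\hat e,\\[2pt] e_3'&=\frac{(1-2sw)\,e_2'-e_2}{2\varepsilon s^2}&&=(1-2sw)\,\hat e-2\varepsilon w^2e_2 .\end{aligned}\tag{6.1}$$
The middle expressions show that $e'=(f_1,e_2',e_3',f_4)$ lies in the orbit of $\Pi f=(f_1,f_3,-f_2,f_4)$. The right-hand sides show that the negative powers of $s$ have cancelled.

Thus the matrix taking $e$ to $e'$ is a power series in $s$ with universal polynomial coefficients. Its value at $s=0$ is $B_\varepsilon(0,-\varepsilon(w^2+\varphi))$.

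Let $F'$ be the matrix of $e'$. Then $[w^{-2}]F'_{22}=1+O(s)$. So the matrix $R(F')$ of Lemma 6.2, taken for the sign $-\varepsilon$, is also such a power series. Let $Y^\varepsilon$ be the product of these two matrices.

At $s=0$ the basis $e'$ differs from the reduced basis $e$ only by a multiple of $e_2$ added to $e_3$. The reduction removes this multiple again. Hence $Y^\varepsilon(F,0)=1$. ∎

By (5.6), Lemma 6.2 applies to the frame $M_0$. Let $R=R(F)$, let $b_0=RT_0$ be the resulting reduced basis, and let $F_0=RF\bar R^{\mathsf T}$ be its matrix. Its coefficients lie in $\mathbb C[[h]]$, and $[w^{-1}](F_0)_{14}=\Delta$. Define
$$\Theta_0=1,\qquad\Theta_{k+1}=Y^{(-1)^k}\Big(\Theta_kF_0\bar\Theta_k^{\mathsf T},\ \frac h{k+1+h\Delta}\Big)\,\Theta_k .\tag{6.2}$$
Apply Proposition 6.3 to $f=\Pi M_{k+1}$. By induction, $b_k=\Theta_kb_0$ is a reduced basis in the orbit of $M_k$.

**Lemma 6.4.** *We have*
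$$\Theta_k=1+\sum_{|\mathbf m|\ge1}h^{|\mathbf m|}S_{\mathbf m}(k)\,\theta_{\mathbf m}(F_0).$$
*The entries of $\theta_{\mathbf m}$ are polynomials over $\mathbb Q$ in $w$ and finitely many coefficients of $F_0$. They do not depend on $k$.*

*Proof.* Treat the coefficients of $F_0$ as indeterminates, and use induction on the order $n$ in $h$. We have
$$\frac h{k+1+h\Delta}=\sum_{m\ge0}(-\Delta)^m\Big(\frac h{k+1}\Big)^{m+1}.$$
By Lemma 2.2(1), the coefficient of $h^n$ in $\Theta_{k+1}-\Theta_k$ is therefore a combination of terms $(\pm1)^k(k+1)^{-a}S_{\mathbf m}(k)$ with $a\ge1$ and $a+|\mathbf m|=n$. Now sum over $k$ and use Lemma 2.2(2). ∎

## 7. Computation of the Anomalous Dimension

Define
$$\Xi=R^{-1}\,\Theta_N\,R\,\Phi=1+O(h).\tag{7.1}$$

**Lemma 7.1.** *Let $\rho=(1-\Xi)q$. Then*
$$\begin{aligned}[x^n]q_1&=[x^n]\rho_1\quad(n\ge-1),&\qquad[x^n]q_3&=[x^n]\rho_3\quad(n\ge2),\\ [x^n]q_2&=[x^n]\rho_2\quad(n\ge0),&[x^n]q_4&=[x^n]\rho_4\quad(n\ge2).\end{aligned}\tag{7.2}$$

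*Proof.* Since $N$ is even, the basis $R^{-1}b_N$ lies in the $\mathcal G_+$-orbit of $M_N$. Its vector is $R^{-1}\Theta_NRp=\Xi q$.

By Lemma 4.1, the components of the vector of $M_N$ contain no powers of $x$ above $x^{-2},x^{-1},x,x$, respectively. These bounds are preserved by $\mathcal G_+$, because $r$ has degree at most two. So they hold for $\Xi q=q-\rho$, and this is (7.2). ∎

The gluing relations (5.2) with $\omega=1$ give
$$[x^{-n}]q_1=(-1)^n[x^n]q_3,\qquad[x^{-n}]q_2=(-1)^{n+1}[x^n]q_4\qquad(n\in\mathbb Z).\tag{7.3}$$
Together with $[x^{-1}]q_2=1$, equations (7.2) and (7.3) express every coefficient of $q$ through those of $\rho$.

We can now state an algorithm. Start from (5.4), and suppose that $q$ is known modulo $h^n$, where $n\ge1$.

- Use (5.5) and Lemma 5.4 alternately to compute $F$ modulo $h^n$ and $\Phi$ modulo $h^{n+1}$.
- Compute $R$ and $F_0$ modulo $h^n$ by Lemma 6.2, and then $\Theta_N$ modulo $h^{n+1}$ by Lemma 6.4.
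- Compute $\Xi$ and $\rho$ modulo $h^{n+1}$. This is possible because
$$\Xi-1=R^{-1}(\Theta_N-1)R\,\Phi+(\Phi-1),$$
and both $\Theta_N-1$ and $\Phi-1$ are $O(h)$.
- Read off the coefficient of $h^n$ in $q$ from (7.2) and (7.3).

*Proof of Theorem 3.3.* Call a quantity attached to the solutions *uniform* if, for each $n$, all numerical coefficients in its term of order $h^n$ are the values at $N$ of fixed elements of $\mathcal H_n$. Here "fixed" means independent of $N$ and of the solution. We use the same word for this property modulo a power of $h$.

By Lemma 2.2(1), uniform series form a ring. This ring is closed under inverses and square roots of scalar series with constant term $1$. It is also closed under the operations $f\mapsto\bar f$ and $f\mapsto[f]_-$, and under re-expansion in $1/w$.

By Lemmas 5.4 and 6.4, each step of the algorithm preserves uniformity to the order stated in that step. The starting value (5.4) is uniform. By induction $q$ and $F$ are uniform to all orders, and hence so is $\Delta=[w^{-1}]F_{14}$.

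Write $\Delta=\sum_n\Delta_n(N)h^n$ with $\Delta_n\in\mathcal H_n$. Since $\gamma=2h\Delta$ is a series in $h^2=-g^2$, the theorem holds with
$$\Gamma_\ell=2(-1)^\ell\Delta_{2\ell-1}.\qquad∎$$

**Example 7.2 (One loop).** By (5.6) we have $\Delta=O(h)$, so $\Phi=1+O(h^2)$. The polynomial part of $x^2$ in $w$ is $w^2-2$, so $R=B_+(0,2-w^2)+O(h)$. To leading order, $(F_0)_{22}=x^{-2}$, $(F_0)_{32}=-x^{-4}$ and $\varphi=2$.

Modulo $h^2$, equation (6.1) gives
$$e_2'=(1+2sw)e_2,\qquad e_3'=(1-2sw)e_3+\varepsilon(8sw-w^2-2)\,e_2' .$$
The reduction removes the last term. Hence
$$\Theta_N=1+2hw\,S_1(N)\operatorname{diag}(0,1,-1,0)+O(h^2).$$
It follows that $\rho_1=O(h^2)$ and
$$\rho_3=-4hS_1(N)\,w(w^2-2)\,x^{-1}+O(h^2).$$
By (7.2) and (7.3), $q_1=-4hS_1(N)\,x^{-2}+O(h^2)$. Then (5.5) gives $\Delta=-4hS_1(N)+O(h^2)$, that is,
$$\gamma=8S_1(N)\,g^2+O(g^4).$$
This is the known one-loop value.

**Remark 7.3.** Apply the inverse Mellin transform of [1, Chapter 2] to $\Gamma_\ell$. At every loop order, the corresponding splitting function is then a combination of harmonic polylogarithms weighted by $1/(1\pm x)$ and a distribution supported at $x=1$.

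## 8. Asymptotic Expansion of the Anomalous Dimension

The idea is that the recurrence (6.2) can be run backwards by changing the sign of $j$.

*Proof of Theorem 3.4.* Let $\mathcal B=\mathbb C[\log y][[1/y]]$. Let $\iota$ be its involution which sends $y$ to $-y$ and fixes $\log y$. It maps $f(y+1)$ to $(\iota f)(y-1)$. Its fixed ring is $\mathbb C[\log y][[y^{-2}]]$.

*Step 1: expansion in the running spin.* In Lemma 6.4, replace each harmonic sum by its asymptotic expansion along even $k$, or along odd $k$. Then substitute $k=y-\frac12-h\Delta$. We obtain two series $\Theta^+(y)$ and $\Theta^-(y)$ in $h$. Their coefficients are series as in $\mathcal B$, and each of their terms is a universal polynomial in $w$ and the coefficients of $F_0$.

Write $F[\Theta]=\Theta F_0\bar\Theta^{\mathsf T}$. By (6.2),
$$\Theta^{-\varepsilon}(y+1)=Y^\varepsilon\Big(F[\Theta^\varepsilon(y)],\ \frac h{y+\frac12}\Big)\,\Theta^\varepsilon(y).\tag{8.1}$$

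*Step 2: reversal.* Now let $F_0$ come from a solution. The chain of frames $M_k$ extends to all $k>N$, by Lemma 4.2 followed by $\Pi$. Indeed, $\beta\ne0$ because each orbit contains a reduced basis, and the denominator of $t$ is $k+1$ or $k+1+2\delta$.

Let $\varepsilon=(-1)^k$. Apply Proposition 6.3 to the frame $M_{k+1}$, which has type $(-\varepsilon,j_{k+1})$, and to its reduced basis $b_{k+1}$. It shows that $Y^{-\varepsilon}(F[\Theta_{k+1}],-h/j_{k+1})\,b_{k+1}$ is a reduced basis in the orbit of $M_k$.

By Lemma 6.2 this basis equals $b_k$ up to the sign of $(e_2,e_3)$. The sign is $+$, since all the matrices $Y^\pm$ are $1+O(h)$. Passing to asymptotic expansions, we get
$$\Theta^\varepsilon(y)=Y^{-\varepsilon}\Big(F[\Theta^{-\varepsilon}(y+1)],\ \frac{-h}{y+\frac12}\Big)\,\Theta^{-\varepsilon}(y+1).$$
Applying $\iota$ shows that the pair $\iota\Theta^\pm$ also satisfies (8.1).

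Suppose the two pairs differ, and let $Z^\pm$ be the lowest-order terms in $h$ of $\Theta^\pm-\iota\Theta^\pm$. Since $Y^\pm=1+O(h)$, equation (8.1) gives $Z^{-\varepsilon}(y+1)=Z^\varepsilon(y)$. So $Z^\pm$ has period two. A periodic element of $\mathcal B$ is constant. But $\iota Z^\pm=-Z^\pm$, so $Z^\pm=0$, a contradiction.

Thus for every $F_0$ that comes from a solution, $\Theta^+$ agrees with its even part $\Theta^+_{\rm ev}=\frac12(\Theta^++\iota\Theta^+)$.

*Step 3: the fixed point.* Run the algorithm of Section 7 with $\Theta^+_{\rm ev}(y)$ in place of $\Theta_N$, treating $y$ as an independent variable. All coefficients that arise are fixed by $\iota$. Let $\mathcal P(y)$ be the resulting series $2h\Delta$.

By the proof of Theorem 3.3 and Lemma 2.2(4), the actual quantities $q$, $F_0$ and $\Delta$ have asymptotic expansions in $N$ at each order in $h$. By Steps 1 and 2, these expansions satisfy the equations of the algorithm with $\Theta^+_{\rm ev}(y)$ evaluated at $y=N+\frac12+\delta(N)$.

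For a given value of $y$, those equations determine their solution uniquely, order by order in $h$. Hence $\gamma(N)\sim\mathcal P\big(N+\frac12+\gamma(N)/2\big)$. ∎

**Remark 8.1.** The known coefficients involve only single-valued multiple zeta values, and in particular no even zeta values. Theorem 3.3 fixes the class of functions and the weight, but it does not prove this finer restriction on the constants.
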